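\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Theorem}{Theorem}

\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ep}{\epsilon}
\newcommand{\Inv}{\mathrm{Inv}}

\title{3d mirror symmetry for toroidal root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
3d mirror symmetry exchanges the K\"ahler and equivariant parameters of the vertex function of the cotangent bundle of the flag variety. Making both sets of parameters elliptic leads to the elliptic genus of affine Laumon space, where this symmetry is no longer visible. We restore it by attaching a vertex function to the toroidal extension of any reduced root system. This function depends on two elliptic nomes and two levels. We prove that it equals the vertex function of the Langlands dual system, with the parameters, the nomes and the levels exchanged. In type $A$, specializing one level gives the elliptic genus of affine Laumon space. We thereby obtain the mirror of this elliptic genus and, at a special value of the other level, its self-duality.
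\end{abstract}

\section{Introduction}
This paper concerns the double elliptic form of 3d mirror symmetry for flag varieties. The vertex functions $V_I(z,a)$ of the cotangent bundle of the full flag variety count quasimaps from $\mathbb{P}^1$ in equivariant $K$-theory. They are indexed by permutations $I$ and depend on K\"ahler parameters $z$, equivariant parameters $a$, and two further parameters $q,\hbar$. Confirming a prediction of Aganagic and Okounkov \cite{AO}, Dinkins \cite{D} showed that the elliptic stable envelope transforms them into the same functions with $z$ and $a$ exchanged. The formal counterpart of this theorem, in which only the diagonal of the stable envelope is visible, is an identity
\begin{equation}\label{intro1}
\overline V_I(z,a)=\overline V^{!}_{I^{-1}}(a,z)
\end{equation}
between normalized power series in both sets of variables. It expresses the bispectral duality of Macdonald theory, which holds for every finite root system \cite{Cher,Ch,NS}. The theorem of \cite{D} has since been extended to bow varieties of finite type $A$ in \cite{BD}.

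Each set of parameters has an elliptic deformation. Passing from Laumon's quasimap spaces to affine Laumon spaces adds a K\"ahler parameter $p$ and an equivariant parameter $v$, which we call a level. The result is Shiraishi's non-stationary Ruijsenaars function \cite{Sh}. Passing from $K$-theory to the elliptic genus adds a nome $w$. Doing both gives a series $\cZ$, studied in \cite{KS,AKMM}, whose limit $v\to1$ diagonalizes the Koroteev--Shakirov Hamiltonians \cite{K}.

A duality exchanging $(z,p)$ with $(a,w)$ has been sought since \cite{BMMM}, see \cite{MM} for a survey and Section 4 of \cite{AKMM} for the case of $\cZ$. The closest result that we know is due to Fukuda, Ohkubo and Shiraishi \cite{FOS}. They relate the limit $p=0$ of $\cZ$ to the limit $w=0$ at one special value of $v$. The bispectral duality conjectured in \cite{Sh} is a different statement, since it has $w=0$ and exchanges $p$ with $v$.

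The obstacle is that $v$ has no partner among the parameters of $\cZ$. We supply one, a second level $u$, by working with the toroidal root system $R\times\ZZ^2$ of an arbitrary finite root system $R$. Fixed points are replaced by pairs of alcoves $(A,B)$. We define a vertex function $\overline V_{A,B}$ by a recursion for its residues, of the kind used by Zamolodchikov \cite{Z} and Givental \cite{G}, see also \cite{SB}. The recursion is heavily overdetermined, so that the existence of a solution is part of our main result.

\begin{Theorem}[Theorem \ref{mainthm}]
For every reduced irreducible root system, and all levels $u,v$ that are not roots of unity, the toroidal vertex functions exist. They satisfy
$$
\overline V_{A,B}(z,p,u;\,a,w,v)=\overline V^{!}_{B,A}(a,w,v;\,z,p,u)
$$
where $\overline V^{!}$ is the vertex function of the Langlands dual root system.
\end{Theorem}

Our second result connects these functions with geometry.

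\begin{Theorem}[Theorem \ref{laumon}]
In type $A$ and for $u=\hbar/q$, the toroidal vertex function is the generating series $\cZ$ of the elliptic genera of affine Laumon spaces.
\end{Theorem}

Together the two theorems give the mirror of $\cZ$, for generic $v$ and to all orders in both nomes. They also show that $\cZ$ is its own mirror when $v=\hbar/q$. All identities are between formal series. We do not study the convergence of the sum over degrees or the limit $u,v\to1$.

The proof in \cite{D} uses the Macdonald difference equations. We have no such equations at generic levels, and argue differently. When $\hbar$ is a power of $q$, we impose the recursions in $a$ and in $z$ simultaneously and expand around $q=1$. This gives a local problem on a product of two infinite toric schemes. In codimension at most two, it is solved by Chalykh's Baker--Akhiezer functions \cite{Ch} for root systems of rank at most two. A cohomological argument glues the local solutions to one function satisfying both recursions. The general case follows by interpolation in $\hbar$.

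\section{Description of the toroidal vertex functions}
\subsection{Definitions}
Let $\Bbbk$ be a field of characteristic zero, and let $u,v\in\Bbbk^\times$ be elements which are not roots of unity. Let $q$ be an indeterminate and put $\KK=\Bbbk(q)$.

Let $R$ be a reduced irreducible root system of rank $r$, with Weyl group $W$ and lattices $Q\subset P$ and $Q^\vee\subset P^\vee$. Write $d_\alpha$ for the squared length of $\alpha$ divided by that of a short root, and define $d_{\alpha^\vee}$ in the same way in $R^\vee$.

\begin{Definition}
A \textit{toroidal root} is an element $\beta=(\alpha,m,m')$ of $\cR=R\times\ZZ\times\ZZ$. We put $\bar\beta=\alpha$ and
$$
z^\beta=z^{\alpha}\,p^{m}\,u^{m'd_\alpha},\qquad a^\beta=a^{\alpha^\vee}\,w^{m'}\,v^{md_{\alpha^\vee}}
$$
Here $z^\lambda$ for $\lambda\in Q$ and $a^\nu$ for $\nu\in Q^\vee$ are formal exponentials.
\end{Definition}
When we speak of linear combinations of toroidal roots, we identify $\beta$ with the vector $(\alpha,m,m'd_\alpha)$. These vectors form an extended affine root system \cite{Sa}. The coroots $(\alpha^\vee,md_{\alpha^\vee},m')$ are obtained from them by a fixed linear isomorphism followed by division by $d_\alpha$.

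For $\mu\in P$, define a substitution fixing $p$ and $w$ by
$$
t_\mu:\quad a^\nu\mapsto w^{\langle\mu,\nu\rangle}a^\nu,\qquad z^\alpha\mapsto u^{d_\alpha\langle\mu,\alpha^\vee\rangle}z^\alpha
$$
It acts on toroidal roots by $m'\mapsto m'+\langle\mu,\alpha^\vee\rangle$. The lattice $P^\vee$ acts in the symmetric way, and we obtain a group
$$
\Gamma=W\ltimes(P\times P^\vee)
$$
which permutes the pairs $(z^\beta,a^\beta)$. Its abelianization is finite. It contains the reflections
$$
r_\beta:\quad z^\lambda\mapsto z^\lambda(z^\beta)^{-\langle\lambda,\bar\beta^\vee\rangle},\qquad a^\nu\mapsto a^\nu(a^\beta)^{-\langle\bar\beta,\nu\rangle}
$$
We also use the shifts $T^\beta:a^\nu\mapsto q^{\langle\bar\beta,\nu\rangle}a^\nu$, which fix $z$. For a function $f$ of $a$,
\begin{equation}\label{refl}
T^{k\beta}f\equiv r_\beta f \pmod{1-q^ka^\beta}
\end{equation}
as one checks on monomials.

\subsection{Alcoves and charts}
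We write $A$ for an alcove of the affine functions $\alpha+m$, and $B$ for an alcove of the affine functions $\alpha^\vee+m'$. For $\beta=(\alpha,m,m')$, let $\sigma_A(\beta)$ be the sign of $\alpha+m$ on $A$ and let $\tau_B(\beta)$ be the sign of $\alpha^\vee+m'$ on $B$.

The monomials $a^\nu w^{j}$ with $\nu+j\geq0$ on $B$ are freely generated by $r+1$ monomials $a_0,\ldots,a_r$, one for each wall of $B$. The affine spaces $U_B=\mathrm{Spec}\,\Bbbk[a_0,\ldots,a_r]$ glue to the smooth toric scheme whose fan is the cone over the alcove decomposition. Let $Y_N$ be its subscheme $w^N=0$. This is Mumford's construction \cite{Mu} of the cover of a degenerating abelian variety. The scheme $Y_N$ is Cohen--Macaulay and flat over $\Bbbk[w]/w^N$, and its irreducible components are proper. We keep the name $U_B$ for its charts.

In the same way, an alcove $A$ gives coordinates $z_0,\ldots,z_r$ on a chart $U_A$ of a scheme $Y^!_N$, on which $p^N=0$.

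\begin{Lemma}\label{coh}
Every regular function on $Y_N$ is a polynomial in $w$. The scheme $X_0=Y_1^!\times Y_1$ has $H^0(X_0,\cO)=\Bbbk$ and $H^1(X_0,\cO)=0$.
\end{Lemma}
\begin{proof}
The region $\Pi_i$ where $|\alpha^\vee|\leq i$ for all $\alpha$ is a convex finite union of closed alcoves. On the corresponding toric variety, $\cO$ has no higher cohomology, by Theorem 9.2.3 of \cite{CLS}. Hence the same holds on the divisor $w=0$, and the functions on this divisor have a basis of monomials $a^\nu w^j$ with $0\leq\min_{\Pi_i}(\nu+j)<1$. If $i'\gg i$, restriction from $\Pi_{i'}$ to $\Pi_i$ kills every basis monomial except $1$. By the K\"unneth formula, the same statements hold for the corresponding open subsets of $X_0$. The inverse systems of functions therefore satisfy the Mittag-Leffler condition and have limit $\Bbbk$. This proves the claims for $Y_1$ and $X_0$. The claim for $Y_N$ follows by induction on $N$.
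\end{proof}

By a \textit{meromorphic function of $a$} we mean a compatible system of meromorphic functions on the schemes $Y_N\otimes\KK$. Dependence on $\hbar$ is required to be Laurent polynomial on each chart of each $Y_N$.

\subsection{Vertex functions}
We use the notation
$$
\varphi(y)=\prod_{i\geq0}(1-q^iy),\quad (y)_j=\frac{\varphi(y)}{\varphi(q^jy)},\quad \theta(y)=\prod_{i\geq0}(1-w^iy)(1-w^{i+1}/y)
$$
and
$$
\{y\}_j=(q/\hbar)^{j/2}\prod_{i=1}^{j}\frac{\theta(\hbar q^{i-1}y)}{\theta(q^iy)}
$$
Fix an alcove $A$. Let $\cR_A$ be the set of roots $\beta=(\alpha,m,0)$ with $\sigma_A(\beta)=1$. These are the positive real roots of an affine root system. For $\beta\in\cR_A$, the set
$$
\Inv(\beta)=\{\gamma\in\cR_A\mid r_\beta\gamma\notin\cR_A\}
$$
is finite, and $\langle\bar\beta,\bar\gamma^\vee\rangle$ is positive on it. The involution $\gamma\mapsto-r_\beta\gamma$ of $\Inv(\beta)$ preserves this number and fixes only $\beta$. Hence
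$$
C_{\beta,k}=\prod_{\gamma\in\Inv(\beta)}\{a^\gamma\}_{k\langle\bar\beta,\bar\gamma^\vee\rangle}
$$
contains no square roots.

\begin{Definition}\label{ver}
A \textit{toroidal vertex function} is a power series $V_A=\sum_d V_d(a)z^d$ in $z_0,\ldots,z_r$, with $V_0=1$, whose coefficients are meromorphic functions of $a$ and which has the following properties.
\begin{itemize}
\item[(V1)] The poles of $V_d$ are simple. They lie on the $P$-translates of the divisors $q^ka^\beta=1$, where $\beta\in\cR_A$, $k\geq1$ and $z^{k\beta}$ divides $z^d$.
\item[(V2)] For $\beta\in\cR_A$ and $k\geq1$, the series $V_A-z^{k\beta}C_{\beta,k}T^{k\beta}V_A$ has no pole along $q^ka^\beta=1$.
\item[(V3)] $t_\mu V_A=V_A$ for all $\mu\in P$.
\end{itemize}
\end{Definition}
Property (V3) says that $V_d$ is elliptic in $a$ up to powers of $u$. For example, if $R=A_1$, $z_1=z^\alpha$ and $a_1=a^{\alpha^\vee}$, the coefficient of $z_1$ is
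$$
-\frac{\theta(\hbar)\,\theta(q/\hbar)\,\theta(qua_1)}{\theta(q)\,\theta(u)\,\theta(qa_1)}
$$

\begin{Proposition}\label{uniq}
A coefficient $V_d$ which satisfies (V3) and has no poles is zero, unless $z^d$ is a power of $p$, in which case it is a series in $w$. Hence $V_A$ is unique up to multiplication by a series in $p$ and $w$. This remains true after extending $\KK$ and specializing $\hbar$.
\end{Proposition}
\begin{proof}
By Lemma \ref{coh}, such a coefficient depends only on $w$. If $z^d$ is not a power of $p$, some $t_\mu$ multiplies $z^d$ by $u^j$ with $j\neq0$, so the coefficient vanishes. If two vertex functions agree below the degree of $z^d$, then (V1)--(V3) show that the difference of their coefficients of $z^d$ has no poles. The second claim follows by induction.
\end{proof}

We will need the residues in a form which involves all toroidal roots. Put
$$
g(y)=\frac{\varphi(y)\varphi(qy)}{\varphi(\hbar y)\varphi(qy/\hbar)},\qquad h_j(y)=\frac{g(q^jy)}{g(y)}=\frac{(\hbar y)_j(qy/\hbar)_j}{(y)_j(qy)_j}
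$$
The rational function $h_j$ equals $1$ at $y=0$ and at $y=\infty$. For $\beta=(\alpha,m,0)\in\cR_A$, choose one element from each pair $\{\gamma,-r_\beta\gamma\}$ in $\Inv(\beta)\setminus\{\beta\}$. Let $J(\beta)\subset\cR$ consist of the roots obtained from the chosen ones by changing the last coordinate arbitrarily, together with the roots $(\alpha,m,m')$ for $m'\geq1$.

\begin{Lemma}\label{res}
Along $q^ka^\beta=1$, the function $C_{\beta,k}$ has the same polar part as
$$
(q/\hbar)^k\frac{(\hbar a^\beta)_{2k}}{(qa^\beta)_{2k}}\prod_{\gamma\in J(\beta)}h_{k\langle\bar\beta,\bar\gamma^\vee\rangle}(a^\gamma)
$$
The factor in front of the product has polar part $c_k/(1-q^ka^\beta)$, where
$$
c_k=-\frac{(\hbar)_k(q/\hbar)_k}{(q)_k(q)_{k-1}}
$$
\end{Lemma}
\begin{proof}
Only the factor $\{a^\beta\}_{2k}$ has a pole along the divisor, and it is simple. Let $\gamma\neq\beta$, $y=a^\gamma$ and $j=k\langle\bar\beta,\bar\gamma^\vee\rangle$. On the divisor we have $a^{-r_\beta\gamma}=q^{-j}/y$. From $\theta(1/y)=-\theta(y)/y$ we get
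$$
\{y\}_j\{q^{-j}/y\}_j=\prod_{i=0}^{j-1}\frac{\theta(\hbar q^iy)\theta(q^{i+1}y/\hbar)}{\theta(q^iy)\theta(q^{i+1}y)}=\prod_{m'\in\ZZ}h_j(w^{m'}y)
$$
In $\{a^\beta\}_{2k}$, the factors containing $w^{m'}$ for a given $m'\geq1$ become $h_{2k}(w^{m'}q^{-k})$ on the divisor. The factors without $w$ give the prefactor. The value of $c_k$ follows from $(\hbar q^{-k})_k=(-\hbar)^kq^{-k(k+1)/2}(q/\hbar)_k$ and $(q^{1-k})_{k-1}=(-1)^{k-1}q^{-k(k-1)/2}(q)_{k-1}$.
\end{proof}
In particular, Definition \ref{ver} is unchanged by $\hbar\mapsto q/\hbar$.

\subsection{Normalization and the dual root system}
For an alcove $B$ and $\beta=(\alpha,m,0)$, put $\beta_B=(\alpha,m,m')$ with $m'$ minimal such that $\tau_B(\beta_B)=1$. Define
$$
\Phi_{A,B}(z)=\exp\left(\sum_{\beta\in\cR_A}\sum_{k\geq1}\frac{(1-\hbar^k)(1-q^k\hbar^{-k})}{k(1-q^k)(1-u^{kd_{\bar\beta}})}\,z^{k\beta_B}\right)
$$
This is a regularized product of $g(z^\beta)$ over the roots with $\sigma_A(\beta)=1$ and $\tau_B(\beta)=-1$. More precisely, expanding $\log g$ gives
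\begin{equation}\label{phiratio}
\frac{\Phi_{A,B'}}{\Phi_{A,B}}=\prod_{\sigma_A(\beta)=1}g(z^\beta)^{(\tau_B(\beta)-\tau_{B'}(\beta))/2}
\end{equation}
The \textit{constant term} of a power series in the $z_i$ and $a_i$ is the sum of its terms of the form $p^iw^j$.

\begin{Definition}\label{vnorm}
The normalized vertex function $\overline V_{A,B}$ is the Taylor series of $\Phi_{A,B}V_A$ at the origin of $U_B$, divided by its constant term.
\end{Definition}
By Proposition \ref{uniq}, it does not depend on the choice of $V_A$.

The map $(\alpha,m,m')\mapsto(\alpha^\vee,m',m)$ identifies the toroidal roots of $R$ with those of $R^\vee$. We write $V^!_B$, $\Phi^!_{B,A}$ and $\overline V^!_{B,A}$ for the objects attached to $R^\vee$, after the substitution
\begin{equation}\label{kap}
z\longleftrightarrow a,\qquad p\longleftrightarrow w,\qquad u\longleftrightarrow v
\end{equation}
Thus $V^!_B$ is a power series in $a_0,\ldots,a_r$ whose coefficients are elliptic in $z$ up to powers of $v$. One may include the usual substitution $\hbar\mapsto q/\hbar$ in (\ref{kap}), since it has no effect on these functions.

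\section{Baker--Akhiezer functions and wall conditions}
Throughout this section we fix $N\geq1$ and an even integer $\ell>0$, and we put
$$
q=e^\ep,\qquad\hbar=q^{\ell+1}
$$
with $\ep$ a formal variable. Let $X=Y^!_N\times Y_N$. It has the same underlying space as $X_0$. Let
$$
\Lambda=\big(\Bbbk[p,w]/(p^N,w^N)\big)[[\ep]],\qquad\fm=(p,w,\ep)
$$
and let $\cK$ be the sheaf of meromorphic functions on $X$. Since $X$ and $X_0$ are Cohen--Macaulay, a meromorphic function on either of them is regular as soon as it is regular in codimension one. The shifts $T^\beta$ are exponentials of $\ep$ times vector fields, so they act on $\cO[[\ep]]$ and $\cK[[\ep]]$.

\subsection{Definitions}
On each chart, one of $a^{\pm\beta}$ is regular. The \textit{$a$-wall} of $\pm\beta$ is the Cartier divisor $a^{\pm\beta}=1$ in $X$. The \textit{$z$-wall} is defined similarly. For a point $o$ of the scheme $X$, let $\cR_a(o)$ be the set of toroidal roots in the linear span of those whose $a$-wall contains $o$. Define $\cR_z(o)$ similarly.

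\begin{Lemma}\label{walls}
The spans of $\cR_a(o)$ and $\cR_z(o)$ map injectively to the span of $R$. In particular, these sets are finite reduced root systems. The sum of their ranks is at most the codimension of $o$.
\end{Lemma}
\begin{proof}
Take an integer combination of coroots whose $a$-walls contain $o$. If its component in $Q^\vee$ vanishes, we get a relation $w^iv^j=1$ at $o$. Since $w$ vanishes at $o$ and $v$ is not a root of unity, $i=j=0$. The same argument applies to $z$-walls. On each toric component of $X$ through $o$, linearly independent roots give independent characters which equal $1$ at $o$. This bounds the codimension.
\end{proof}
So a point of codimension one lies on at most one wall.

Put $[y]=y^{1/2}-y^{-1/2}$, $M=\ell(\ell+1)/2$ and $b(y)=\prod_{j=1}^\ell[q^jy]$. Since $\ell$ is even, $b$ is a Laurent polynomial in $y$, and
\begin{equation}\label{bg}
g(y)=\prod_{j=1}^{\ell}\frac{1-q^jy}{1-q^{-j}y}=q^{M}\frac{b(y)}{b(1/y)},\qquad \frac{b(q^{2k}y)}{b(y)}=(q/\hbar)^k\frac{(\hbar y)_{2k}}{(qy)_{2k}}
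\end{equation}

\begin{Definition}
A \textit{polarization} is a pair $\pi=(\sigma,\tau)$ of odd functions $\cR\to\{\pm1\}$ such that, for some constant $c$, we have $\sigma(\alpha,m,m')=1$ whenever $m>c$ and $\tau(\alpha,m,m')=1$ whenever $m'>c$. To it we attach the symbolic product
$$
G_\pi=\prod_{\beta\in\cR/\pm}q^{\sigma(\beta)\tau(\beta)M/2}\;b(a^{\sigma(\beta)\beta})\;b(z^{\tau(\beta)\beta})
$$
\end{Definition}
The product diverges, but ratios $G_\pi/G_{\pi'}$, taken factor by factor, are well defined. Indeed, if $\sigma(\beta)=\tau(\beta)=1$, then by (\ref{bg}) changing $\sigma(\pm\beta)$ divides the factor of $\beta$ by $g(a^\beta)$, and changing $\tau(\pm\beta)$ divides it by $g(z^\beta)$. With finitely many exceptions, the nontrivial factors of a ratio are therefore $g(a^\beta)^{\pm1}$ with $m$ bounded and $m'$ large, or $g(z^\beta)^{\pm1}$ with $m'$ bounded and $m$ large. On any chart almost all of them equal $1$, because $p^N=w^N=0$. Each factor lies in $1+\ep\cK[[\ep]]$ and is a unit of $\cO[[\ep]]$ away from the walls of its root.

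The pairs $(\sigma_A,\tau_B)$ are polarizations. Moreover, for every point $o$ we can choose $\sigma$ which is invariant under the Weyl group of $\cR_a(o)$ outside $\cR_a(o)$, and arbitrary on $\cR_a(o)$. By Lemma \ref{walls}, there is a real linear form $f(\alpha)+m$ vanishing on $\cR_a(o)$. Let $\sigma$ be its sign, and break ties by a generic linear form vanishing on $\cR_a(o)$. The same applies to $\tau$ and $\cR_z(o)$.

We now introduce the operators
$$
Z^\beta=z^\beta T^\beta,\qquad \check Z^\beta=a^\beta\check T^\beta
$$
where $\check T^\beta$ sends $z^\lambda$ to $q^{\langle\lambda,\bar\beta^\vee\rangle}z^\lambda$ and fixes $a$. A direct calculation gives $Z^\beta\check Z^\gamma=\check Z^\gamma Z^\beta$. Hence
\begin{equation}\label{comm}
\text{$Z^\beta$ and functions of $a$ commute with $\check Z^\gamma$ and functions of $z$.}
\end{equation}

\begin{Definition}\label{sol}
A \textit{solution} on an open set $U\subset X$ is a family $F_\pi\in\cK(U)[[\ep]]$, indexed by polarizations, with $F_{\pi'}=F_\pi G_\pi/G_{\pi'}$, which satisfies the following conditions at every point $\fd\in U$ of codimension one.
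\begin{itemize}
\item[(S0)] If $\fd$ is on no wall, then $F_\pi\in\cO_\fd[[\ep]]$.
\item[(Sa)] Suppose that $\fd$ is on the $a$-wall of $\beta$, with the sign chosen so that $z^\beta$ is regular at $\fd$. Take $\pi$ with $\sigma$ invariant under $r_\beta$ outside $\pm\beta$. Then $H=b(a^{\sigma(\beta)\beta})F_\pi$ lies in $\cO_\fd[[\ep]]$ and
\begin{equation}\label{qi}
(1-Z^{k\beta})H\equiv0\pmod{1-q^ka^\beta},\qquad k=1,\ldots,\ell
\end{equation}
\item[(Sz)] If $\fd$ is on a $z$-wall, the image of (Sa) under (\ref{kap}) and $\sigma\leftrightarrow\tau$ holds.
\end{itemize}
\end{Definition}
Condition (Sa) does not depend on the choices. Another $\pi$ multiplies $H$ by a function of $z$ and an $r_\beta$-invariant function of $a$, both units at $\fd$. This preserves (\ref{qi}) by (\ref{refl}). If both $z^{\pm\beta}$ are regular, applying $Z^{-k\beta}$ turns the condition for $\beta$ into that for $-\beta$. Solutions form a sheaf of $\Lambda$-modules, closed under $\ep$-adic limits. The group $\Gamma$ acts on them by $(xF)_{x\pi}=x(F_\pi)$.

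\subsection{Local properties of solutions}
Suppose that $F_\pi\in\fm^j\cK[[\ep]]$. By flatness, its class modulo $\fm^{j+1}$ is a meromorphic function on $X_0$ with values in $\fm^j/\fm^{j+1}$. This class does not depend on $\pi$, and we call it the \textit{leading term}. The proof of the next lemma adapts the Vandermonde argument that is standard for Baker--Akhiezer functions.

\begin{Lemma}\label{lead}
The leading term of a solution is regular.
\end{Lemma}
\begin{proof}
It suffices to check this at a point $\fd$ of codimension one, which we may take on the $a$-wall of $\beta$. Write $T^\beta=e^{2\ep\partial}$, so that $\partial a^\beta=a^\beta$. Let $H_i$ be the class of $\partial^iH/i!$ in $(\cO_\fd/(1-a^\beta))[[\ep]]$. This ring is flat over $\Lambda$, and $H_i$ lies in $\fm^j$ times it. Applying $e^{-k\ep\partial}$ to (\ref{qi}) gives
$$
\sum_{i\geq0}\big((-1)^i-z^{k\beta}\big)k^i\,\ep^iH_i=0,\qquad k=1,\ldots,\ell
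$$
The determinant of the coefficients with $0\leq i<\ell$ is a polynomial in $z^\beta$ with rational coefficients. At $z^\beta=0$ it is a nonzero Vandermonde determinant. The value of $z^\beta$ at $\fd$ is zero or transcendental, so the determinant is a unit. For $i<\ell$ it follows that $\ep^iH_i\equiv0$ modulo $\ep^\ell\fm^j$, and hence that $H_i\equiv0$ modulo $\fm^{j+1}$. So the leading term of $H$ is divisible by $(1-a^\beta)^\ell$. Since $b(y)\equiv[y]^\ell$ modulo $\ep$, the leading term of $F$ is regular.
\end{proof}

We use the following result for finite root systems. In its statement, $\ell$ may be any positive integer, $a^\alpha$ stands for $a^{\alpha^\vee}$, and $\rho,\rho^\vee$ are the half sums of the positive roots and coroots.

\begin{Theorem}[\cite{Ch} Sections 3 and 4, see also \cite{CE} Section 3]\label{chal}
For a finite reduced root system there is a Laurent polynomial
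$$
\Psi_\ell(z,a)\in z^{\ell\rho}a^{\ell\rho^\vee}\,\mathbb{Q}(q^{1/2})[Q\times Q^\vee]
$$
with the following properties. Its exponents in $z$ and $a$ lie in the convex hulls of $W\ell\rho$ and $W\ell\rho^\vee$. Its coefficient of $z^{-\ell\rho}$ is $\prod_{\alpha>0}b(a^\alpha)$. For every root $\alpha$ and $1\leq k\leq\ell$, the polynomial $(1-Z^{k\alpha})\Psi_\ell$ is divisible by $1-q^ka^\alpha$, and $(1-\check Z^{k\alpha})\Psi_\ell$ is divisible by $1-q^kz^\alpha$.
\end{Theorem}
This is the Baker--Akhiezer function divided by the plane wave. One family of divisibility conditions is its definition, and the other is Chalykh's duality theorem. For a reducible system one takes a product.

By the proof of Lemma \ref{lead}, the lowest term of $\Psi_\ell$ in $\ep$ is divisible by $\prod_{\alpha>0}[z^\alpha]^\ell[a^\alpha]^\ell$. The bound on the exponents makes the quotient a constant. The coefficient of $z^{-\ell\rho}$ then shows that $\Psi_\ell$ is regular at $\ep=0$, with
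\begin{equation}\label{class}
\Psi_\ell\big|_{\ep=0}=\pm\prod_{\alpha>0}[z^\alpha]^\ell[a^\alpha]^\ell
\end{equation}

Let $o\in X$ have codimension at most two. Put $\Gamma_o=\{1,r_\beta\}$ if $o$ lies on both the $a$-wall and the $z$-wall of a root $\beta$, and $\Gamma_o=\{1\}$ otherwise.

\begin{Lemma}\label{local}
There is a $\Gamma_o$-stable affine neighborhood $U_o$ of $o$ such that every $\Gamma_o$-invariant regular function on $U_o\cap X_0$ is the reduction modulo $\fm$ of a $\Gamma_o$-invariant solution on $U_o$.
\end{Lemma}
\begin{proof}
Choose a chart $U_A\times U_B$ containing $o$, and write $\cR_a,\cR_z$ for $\cR_a(o),\cR_z(o)$. Choose $\pi=(\sigma,\tau)$ so that $\sigma$ equals $\sigma_A$ on $\cR_a$ and is invariant under the Weyl group of $\cR_a$ elsewhere, and similarly for $\tau$, $\tau_B$ and $\cR_z$. This defines positive systems $\cR_a^+$ and $\cR_z^+$.

Only $a$-walls with bounded $m'$ meet the chart. All but finitely many of them belong to roots with $z^\beta=0$ on the chart and $\sigma(\beta)=1$. On such a wall, (Sa) says that $b(a^\beta)F_\pi$ is regular and divisible by each factor of $b(a^\beta)$. Each of these factors is a nonzerodivisor modulo any other, so the condition says exactly that $F_\pi$ is regular. We call these walls, and the analogous $z$-walls, \textit{negligible}. We take $U_o$ so small that every wall meeting it is negligible or contains $o$. We also arrange that $a^\beta$ for $\beta\in\cR_a$ and $z^\gamma$ for $\gamma\in\cR_z$ are units on $U_o$.

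Suppose first that $\Gamma_o$ is trivial. For the root system $\cR_a$, write $z^{\ell\rho}\Psi_\ell=\sum_\lambda\psi_\lambda(a)z^\lambda$, where each $\lambda$ is a sum of roots in $\cR_a^+$. The operator $S_a=\sum_\lambda\psi_\lambda(a)Z^\lambda$ preserves $\cO[[\ep]]$ on $U_o$. By Theorem \ref{chal}, $(1-Z^{k\beta})S_a$ is divisible on the left by $1-q^ka^\beta$ for $\beta\in\cR_a^+$ and $1\leq k\leq\ell$. Define $S_z$ symmetrically. For $f\in\cO(U_o)$ put
$$
F_\pi=\frac{S_aS_zf}{\prod_{\beta\in\cR_a^+}b(a^\beta)\prod_{\gamma\in\cR_z^+}b(z^\gamma)}
$$
To check (Sa) for $\beta\in\cR_a^+$, modify $\sigma$ on $\cR_a$ so that it becomes $r_\beta$-invariant outside $\pm\beta$. Then $H$ is $S_a(S_zf)$ multiplied by a function of $z$ and an $r_\beta$-invariant function of $a$, both units at $\fd$. So (\ref{qi}) holds. By (\ref{comm}) we have $S_aS_z=S_zS_a$, and (Sz) holds for the same reason. By (\ref{class}), the reduction of this solution is
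$$
\pm f\prod_{\beta\in\cR_a^+}(1-z^\beta)^\ell\prod_{\gamma\in\cR_z^+}(1-a^\gamma)^\ell
$$
If $\cR_a$ has rank two, no $z$-wall contains $o$, by Lemma \ref{walls}. If $\cR_a=\{\pm\beta\}$, the $z$-wall of $\beta$ does not contain $o$, by assumption. So the first product is a unit at $o$, and likewise the second. After shrinking $U_o$, every function is obtained.

Now suppose that $\Gamma_o=\{1,r_\beta\}$, so that $\cR_a=\cR_z=\{\pm\beta\}$. The reflection $r_\beta$ is the product of two involutions, one on each factor of $X$, and both fix $o$. Take $U_o$ stable under both, with $1+z^\beta$ and $1+a^\beta$ invertible. Let $f_1,f_2\in\cO(U_o)$ be invariant under both involutions. Using the rank one polynomials in the variables $z^\beta,a^\beta$, put
$$
F_\pi=\frac{f_1\Psi_\ell+f_2\,(z^{\beta/2}+z^{-\beta/2})(a^{\beta/2}+a^{-\beta/2})\Psi_{\ell+1}}{b(a^{\sigma(\beta)\beta})\,b(z^{\tau(\beta)\beta})}
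$$
The numerator has integer exponents. By Theorem \ref{chal} and (\ref{refl}), this is a solution. Its reduction is
$$
\pm f_1\pm f_2\,(z^\beta-z^{-\beta})(a^\beta-a^{-\beta})
$$
Every $r_\beta$-invariant function has this form. Indeed, it is the sum of a function even under both involutions and a function odd under both, and the latter vanishes on the two walls. Averaging $F$ over $\Gamma_o$ finishes the proof.
\end{proof}

\subsection{The global solution}
\begin{Proposition}\label{glob}
There is a $\Gamma$-invariant solution $F$ on $X$ with $F\equiv1$ modulo $\fm$.
\end{Proposition}
\begin{proof}
Consider the open sets $xU_o$, indexed by pairs $(o,x\Gamma_o)$, where $o$ has codimension at most two and $x\in\Gamma$. Their union $X^\circ$ is $\Gamma$-stable, and its complement has codimension at least three. Since $X_0$ is Cohen--Macaulay, removing this complement does not change $H^0(\cO)$ or $H^1(\cO)$. These groups are therefore $\Bbbk$ and $0$, by Lemma \ref{coh}.

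By Lemma \ref{local}, choose a $\Gamma_o$-invariant solution $F^o\equiv1$ on each $U_o$. Place the solution $xF^o$ on $xU_o$. Suppose that these solutions agree modulo $\fm^j$ on overlaps, which is true for $j=1$. By Lemma \ref{lead}, the leading terms of their differences form a $\Gamma$-invariant \v{C}ech cocycle with values in $\cO_{X_0}\otimes\fm^j/\fm^{j+1}$.

This cocycle is the coboundary of a cochain, which is unique up to adding a constant. The group $\Gamma$ acts on the affine space of such cochains by translations. Its abelianization is finite, so the action is trivial and the cochain is $\Gamma$-invariant. In particular, its component on $U_o$ is $\Gamma_o$-invariant. By Lemma \ref{local}, this component is the leading term of a combination of $\Gamma_o$-invariant solutions with coefficients in $\fm^j$. After subtracting this combination from $F^o$, the solutions agree modulo $\fm^{j+1}$.

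The corrections converge $\ep$-adically, because $p$ and $w$ are nilpotent. In the limit we get an invariant solution on $X^\circ$. It is a solution on $X$, since Definition \ref{sol} involves only points of codimension at most one.
\end{proof}

\section{3d mirror symmetry of vertex functions}
We return to indeterminate $q$ and $\hbar$.

\begin{Theorem}\label{mainthm}
The vertex functions $V_A$ and $V^!_B$ exist for all alcoves $A$ and $B$, and
$$
\overline V_{A,B}=\overline V^!_{B,A}
$$
in $\KK[\hbar^{\pm1}][[z_0,\ldots,z_r,a_0,\ldots,a_r]]$.
\end{Theorem}

We first show that for $\hbar=q^{\ell+1}$ both sides are expansions of the solution in Proposition \ref{glob}. We then interpolate in $\hbar$.

\subsection{Expansion of the global solution}
Let $F$ be as in Proposition \ref{glob}, and let $F_{A,B}$ be its component for the polarization $(\sigma_A,\tau_B)$.

\begin{Lemma}\label{expand}
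The function $F_{A,B}$ has a Taylor series at the origin of $U_A\times U_B$. The expansion
$$
E=F_{A,B}/\Phi_{A,B}=\sum_dE_d\,z^d
$$
does not depend on $B$. Up to a unit of $\Lambda$, it satisfies Definition \ref{ver} modulo $(p^N,w^N)$, over the field $\Bbbk((\ep))$ and with $\hbar=q^{\ell+1}$.
\end{Lemma}
\begin{proof}
Along the $a$-wall of a root with $\sigma_A(\beta)=1$, the function $b(a^\beta)F_{A,B}$ is regular, since it differs from $H$ by a unit. If $z^\beta=0$ on $U_A$, then $F_{A,B}$ itself is regular there, as we saw in the proof of Lemma \ref{local}. Put
$$
D_B=\prod_\beta\prod_{k=1}^\ell\theta(q^ka^{\beta_B})
$$
where $\beta$ runs over the finitely many roots in $\cR_A$ with $z^\beta\neq0$ on $U_A$. Define $D^!_A$ symmetrically. Then $D^!_AD_BF_{A,B}$ is regular in codimension one on $U_A\times U_B$, and so it is regular. Both $D_A^!$ and $D_B$ equal $1$ at the origin. This gives the Taylor series, and shows that $D_BE_d\in\cO(U_B)[[\ep]]$.

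The ratio $F_{A,B'}/F_{A,B}$ is the right side of (\ref{phiratio}), so $E$ is independent of $B$. A translation $t_\mu$ fixes $\sigma_A$ and sends $\tau_B$ to some $\tau_{B'}$. It sends $F_{A,B}$ to $F_{A,B'}$ and $\Phi_{A,B}$ to $\Phi_{A,B'}$. Hence $E$ satisfies (V3).

Each ratio $D_B/D_{B'}$ is a monomial times a unit of $\Bbbk[[\ep]]$. So the coefficients of $D_BE_d$ in $\ep$ extend to sections of one fixed line bundle on $Y_N$. The closure of $U_B$ in $Y_N$ is proper, so these coefficients span a finite-dimensional space. Therefore $D_BE_d\in\cO(U_B)\otimes\Bbbk[[\ep]]$. This shows that $E_d$ is a meromorphic function on $Y_N\otimes\Bbbk((\ep))$, with at most simple poles along the zeros of the $D_B$.

Now let $\beta\in\cR_A$ and $1\leq k\leq\ell$. Reversing $\sigma_A$ on $\pm J(\beta)$ makes it $r_\beta$-invariant outside $\pm\beta$. This multiplies $F_{A,B}$ by a product $\Pi$ of constant multiples of $g(a^\gamma)$ over $\gamma\in J(\beta)$. Condition (\ref{qi}) becomes
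$$
b(a^\beta)F_{A,B}\equiv z^{k\beta}\,\frac{T^{k\beta}\Pi}{\Pi}\;T^{k\beta}\big(b(a^\beta)F_{A,B}\big)\pmod{1-q^ka^\beta}
$$
After clearing the denominators that come from other walls, this congruence holds on the whole chart. Indeed, $e^{-k\ep\partial}$ turns it into a congruence modulo $1-a^\beta$, and the wall has no embedded points. Now expand in $z$, pass to $\Bbbk((\ep))$ and divide by $b(a^\beta)\Phi_{A,B}$. By (\ref{bg}) and Lemma \ref{res}, the result is (V2). For $k>\ell$, the series $E$ has no pole along $q^ka^\beta=1$ and $c_k=0$, so (V2) holds in this case too.

The divisibility requirement in (V1) follows from (V2) and (V3). In particular, $E_0$ has no poles. By Lemma \ref{coh} it belongs to $\Lambda$, and it is a unit since $F\equiv1$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
\begin{proof}[Proof of Theorem \ref{mainthm}]
Fix $A$, $B$ and $N$, and work modulo $(p^N,w^N)$. We look for $V_A$ whose Taylor series at the origin of $U_B$ has constant term $1$. By Proposition \ref{uniq}, there is at most one. By Lemma \ref{expand}, there is one over $\Bbbk((\ep))\supset\KK$ when $\hbar=q^{\ell+1}$ with $\ell$ even and positive. Call it $V^{(\ell)}$.

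We construct $V_d$ by induction on the degree. For $d\neq0$, the conditions (V1), (V3) and the normalization are linear and homogeneous, and they do not involve $\hbar$. They define a $\KK$-vector space $\mathcal{M}_d$. Since $P$ has finitely many orbits on alcoves, these conditions and (V2) can be written on finitely many charts, and so they are compatible with extension of the field. Condition (V2) takes the form
$$
L(V_d)=y(\hbar)
$$
Here $L$ is the $\KK$-linear map sending an element of $\mathcal{M}_d$ to its polar parts. It is injective by Proposition \ref{uniq} and independent of $\hbar$. The right side is computed from the earlier coefficients and is a Laurent polynomial in $\hbar$.

By uniqueness, the earlier coefficients specialize to those of $V^{(\ell)}$. So $y(q^{\ell+1})$ lies in the image of $L$ for infinitely many $\ell$. The class of $y(\hbar)$ in the cokernel of $L$ is then a Laurent polynomial with infinitely many zeros, and it vanishes. This gives $V_d\in\mathcal{M}_d\otimes\KK[\hbar^{\pm1}]$. The results for different $N$ are compatible by uniqueness, so $V_A$ exists. The same argument applies to $R^\vee$.

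By Lemma \ref{expand}, the specialization of $\overline V_{A,B}$ at $\hbar=q^{\ell+1}$ is, modulo $(p^N,w^N)$, the Taylor series of $F_{A,B}$ divided by its constant term. Definition \ref{sol} and the group $\Gamma$ are symmetric under (\ref{kap}). So the same lemma, applied to $R^\vee$ and to the same solution $F$, gives the same description of $\overline V^!_{B,A}$.

Since $N$ is arbitrary, each coefficient of $\overline V_{A,B}-\overline V^!_{B,A}$ vanishes at $\hbar=q^{\ell+1}$ for all even $\ell>0$. It is a Laurent polynomial in $\hbar$, so it is zero.
\end{proof}

\section{3d mirror symmetry of affine Laumon spaces}
Let $R=A_{n-1}$, and let $A$ be the fundamental alcove. We index the $z_i$ by $\ZZ/n$, so that $p=z_1\cdots z_n$. Introduce variables $s_i$ for $i\in\ZZ$ with $s_{i+n}=vs_i$. The roots $\beta\in\cR_A$ correspond to pairs $i<j$ with $i\not\equiv j$ modulo $n$, up to simultaneous translation by $n$, and
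$$
z^\beta=z_i\cdots z_{j-1},\qquad a^\beta=s_j/s_i
$$

The torus fixed points of the affine Laumon spaces are isolated. They are indexed by arrays of nonnegative integers $d_{l,j}$, for $j\leq l$, such that
$$
d_{l+n,j+n}=d_{l,j},\qquad d_{l,j}\geq d_{l+1,j},\qquad d_{l,j}=0\ \text{ for }l-j\gg0
$$
Put $x_{l,j}=q^{-d_{l,j}}s_j$ and $\mathcal{V}_l=\sum_{j\leq l}x_{l,j}$, and let $*$ invert all variables. Up to the choice of coordinates on the torus, the tangent character $\mathcal{T}_d$ computed in \cite{FFNR} is given by $(1-q^{-1})\mathcal{T}_d=K$, where
\begin{equation}\label{char}
K=\sum_{l=1}^n\mathcal{V}_l^*(\mathcal{V}_{l+1}-\mathcal{V}_l)-\sum_{l=1}^n\sum_{j\leq l}\frac{s_{l+1}}{s_j}
\end{equation}
This is a finite sum. With $\mathcal{E}_l=\sum_{j\leq l}(x_{l,j}-s_j)$, summation by parts gives
\begin{equation}\label{char2}
K=\sum_{l=1}^n\Big(\mathcal{E}_l^*(\mathcal{E}_{l+1}-\mathcal{E}_l)+s_{l+1}\mathcal{E}_l^*-s_l^{-1}\mathcal{E}_l\Big)
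\end{equation}
Writing $|d_l|=\sum_jd_{l,j}$, the generating series of the elliptic genera is
$$
\cZ=\sum_d\ \prod_{l=1}^n(qz_l/\hbar)^{|d_l|}\prod_{\chi\in\mathcal{T}_d}\frac{\theta(\hbar\chi/q)}{\theta(\chi)}
$$

\begin{Theorem}\label{laumon}
The series $\cZ$ is a toroidal vertex function with $u=\hbar/q$.
\end{Theorem}
The proof compares two sums of residues of one integrand, in the manner of the pole cancellation in \cite{AO}.

\begin{proof}
By (\ref{char2}), setting $q=1$ in $\mathcal{T}_d$ gives $\sum_{l,j}d_{l,j}(s_{l+1}/s_j+s_j/s_l)$. So $\mathcal{T}_d$ has rank $2\sum_l|d_l|$, and its determinant is $\prod_l(s_{l+1}/s_l)^{|d_l|}$ up to a power of $q$. Replacing $\chi$ by $w\chi$ multiplies $\theta(\hbar\chi/q)/\theta(\chi)$ by $q/\hbar=u^{-1}$. This proves (V3).

The poles of $\cZ$ lie on translates of the divisors $a^\beta=q^{\pm k}$, with $\beta\in\cR_A$ and $k\geq0$. These divisors stay distinct whenever $v$ is not a root of unity. To study them, we may therefore take $q,\hbar,v,w$ to be generic complex numbers with $|w|<1$. Fix $\beta=(i,j)$ and $k\geq0$, and let $s_i,s_j$ vary near a general point of the divisor $q^ka^\beta=1$. We bound the degree in $z$, so that all sums are finite.

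Choose a germ of a function $G$ at each point of $\mathbb{C}^\times$ so that $G(qy)=\{y\}_1G(y)$. We do this by setting $G=1$ near one point of each $q^\ZZ$-orbit, taking the point $q^{-1}$ in the orbit of $1$. At the points we need, $G$ is then holomorphic and nonzero, except for simple poles at $1,q,q^2,\ldots$. Extend $G$ multiplicatively to sums of monomials, assigning to a constant monomial $q^c$ with $c\geq0$ the residue of $G(y)\,dy/y$ there. Since $1$ is not a weight of $\mathcal{T}_d$, the summand of $\cZ$ is $G(K)\prod_lz_l^{|d_l|}$.

Let $\mathcal{X}_l=x_{l,i}$ for $i\leq l<j$, and $\mathcal{X}_l=x_{l,i}+x_{l,j}$ for $l\geq j$. There is an $L$ such that $\mathcal{X}_l=s_i+s_j$ for all $l\geq L$. Regard the terms of the $\mathcal{X}_l$ with $l<L$ as independent variables near the orbit $q^\ZZ s_i$, and let their translates be determined by periodicity. By (\ref{char}), the monomials of $K$ that take values near $q^\ZZ$ add up to
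$$
\sum_{l=i}^{L-1}\mathcal{X}_l^*(\mathcal{X}_{l+1}-\mathcal{X}_l)-a^\beta
$$
So the summand of $G(a^\beta)\cZ$ is $\prod_lG(\mathcal{X}_l^*(\mathcal{X}_{l+1}-\mathcal{X}_l))$ times a factor which is holomorphic and symmetric in each $\mathcal{X}_l$. We sum over the rows in increasing order of $l$.

Summing over the rows $l<j$ gives a function $f(y_1,y_2)$ of $(y_1,y_2)=(x_{j,i},x_{j,j})$. It has at most simple poles along $y_1/y_2\in q^\ZZ$, coming from $G(y_2/x_{j-1,i})$. The sum $f(y_1,y_2)+f(y_2,y_1)$ is the integral of a holomorphic function of $x$ against $G(y_1/x)G(y_2/x)\,dx/x$, over small circles around the points of the orbit. Hence it is holomorphic. Let $\xi$ be a $q$-periodic local coordinate along the orbit. The function
$$
\big(\xi(y_1)-\xi(y_2)\big)\big(f(y_1,y_2)-f(y_2,y_1)\big)
$$
is also holomorphic and symmetric.

For $l\geq j$, write $\mathcal{X}_{l+1}=y_1+y_2$. The sum over row $l$ runs over $\mathcal{X}_l=q^{-c_1}y_1+q^{-c_2}y_2$ with $c_1,c_2\geq0$. Applied to a holomorphic symmetric function $\psi$, it gives a constant multiple of
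$$
\oint\!\!\oint\psi(x_1,x_2)\,\frac{\prod_{e,e'=1}^2G(y_{e'}/x_e)}{G(x_1/x_2)G(x_2/x_1)}\,\frac{dx_1\,dx_2}{x_1x_2}
$$
over the same circles. Indeed, the residues with $x_1/x_2\in q^\ZZ$ vanish, because the denominator has a pole there. So this sum preserves holomorphic symmetric functions. It also commutes with multiplication by $\xi(y_1)-\xi(y_2)$.

Let $\Sigma_1$ and $\Sigma_2$ be the results of summing $f(y_1,y_2)$ and $f(y_2,y_1)$ over all remaining entries. We have shown that $\Sigma_1+\Sigma_2$ is holomorphic, and that each of $\Sigma_1,\Sigma_2$ has at most a simple pole along the divisor.

By construction, $\Sigma_1=G(a^\beta)\cZ$. The arrays $x_{l,j}$ in $\Sigma_2$ are those of the series $\cZ'$ obtained from $\cZ$ by applying $r_\beta$ to the variables $a$ only. This substitution adds $\sum_{\gamma\in\Inv(\beta)}(a^{r_\beta\gamma}-a^\gamma)$ to the last sum in (\ref{char}). Also, each row with $i\leq l<j$ has degree larger by $k$ in $\Sigma_2$ than in $\cZ'$. Hence
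$$
\Sigma_2=z^{k\beta}\,G(a^{-\beta})\prod_{\gamma\in\Inv(\beta)\setminus\{\beta\}}\frac{G(a^{r_\beta\gamma})}{G(a^\gamma)}\ \cZ'
$$
The factor $G(a^{-\beta})$ has a simple pole, so $\cZ'$ is holomorphic. In other words, $\cZ$ has no pole along $a^\beta=q^k$ for $k\geq0$. For $k\geq1$, the factor $G(a^\beta)$ is a unit, so the pole of $\cZ$ along $q^ka^\beta=1$ is at most simple. The polar parts of $G(a^{-\beta})$ and $G(q^{2k}a^\beta)$ are opposite. By (\ref{refl}), the holomorphy of $\Sigma_1+\Sigma_2$ is therefore exactly (V2). The divisibility requirement in (V1) follows from it.
\end{proof}

Let $\overline\cZ_B$ be obtained from $\cZ$ by the normalization of Definition \ref{vnorm}. Theorems \ref{mainthm} and \ref{laumon} give the mirror of the elliptic genus.

\begin{Corollary}\label{mirr}
For every alcove $B$, we have $\overline\cZ_B=\overline V^!_{B,A}$ at $u=\hbar/q$. In particular, up to an overall series in $p$ and $w$, the Taylor coefficients of $\overline\cZ_B/\Phi^!_{B,A}$ in $a_0,\ldots,a_{n-1}$ are meromorphic functions of the K\"ahler parameters. They are elliptic with nome $p$ up to powers of $v$, and they are determined by the mirror of the recursion (V1)--(V3).
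\end{Corollary}

Taking $\Bbbk=\mathbb{Q}(u)$ and $v=u$, we can apply Theorem \ref{laumon} to both sides.

\begin{Corollary}\label{self}
Let $v=\hbar/q$ and let $B$ be the fundamental alcove, so that $a_i=s_{i+1}/s_i$ for $1\leq i<n$ and $a_0=ws_1/s_n$. Then $\overline\cZ_B$ is invariant under the simultaneous exchange $z_i\leftrightarrow a_i$ for all $i$, which also exchanges $p$ and $w$.
\end{Corollary}

Corollary \ref{self} is the form that the fiber-base duality of doubly periodic brane webs \cite{HIV} is expected to take here. Its case $z_0=0$ relates the elliptic genus of Laumon space to Shiraishi's function at a special level, as in \cite{FOS}. The case $a_0=0$ of Corollary \ref{mirr} extends this relation to Shiraishi's function at a generic level.

Finally, the alcoves $B$ with a vertex at the origin correspond to permutations $I$. Setting $z_0=a_0=0$ turns $\cZ$ into the vertex function $V_I$ of \cite{D}, with K\"ahler parameters $qz_l/\hbar$. It turns $\Phi_{A,B}$ into the inverse of the limit of $V_I$ at $a=0$, as computed there. After this specialization, the left side of Theorem \ref{mainthm} does not involve $v$ and the right side does not involve $u$. So both levels drop out, and the theorem becomes (\ref{intro1}).

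\end{document}
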